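\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}{\bf Lemma}[section]
\newtheorem{proposition}{\bf Proposition}[section]
\newtheorem{corollary}{\bf Corollary}[section]
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Finiteness of steady Ricci solitons]{Finiteness of four-dimensional steady Ricci solitons\\ with spherical link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Steady Ricci soliton; Ricci flow; singularity model; diffeomorphism finiteness}
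\subjclass[2020]{Primary 53C25; Secondary 53E20, 53C21, 53C23}

\begin{abstract}
We prove that, for each spherical space form $\mathbb S^3/\Gamma$, only finitely many smooth four-manifolds carry a steady gradient Ricci soliton asymptotic to the cylinder over $\mathbb S^3/\Gamma$. These solitons form a family that is compact up to isolated conical singularities, and they satisfy a Hitchin--Thorpe inequality with an error of order $|\Gamma|^2$. No symmetry, complex structure or sign of the curvature is assumed. The main estimate holds in every dimension $n\ge4$: the levels of the potential remain almost round necks until their radius drops to a constant multiple of $|\Gamma|$. Appleton's solitons show that this order is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \textit{steady gradient Ricci soliton} (steady GRS) is a complete connected Riemannian manifold $(M^n,g)$ together with a smooth potential $f$ such that
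\begin{equation}\label{grs}
 \Ric+\nabla^2f=0.
\end{equation}
Under the Ricci flow such a metric moves only by diffeomorphisms, and it describes the cap that closes off a degenerate neck~\cite{Hamilton}. To understand neck singularities, one therefore needs to know which steady GRS can cap a given neck.

In dimension three there is a single answer: by Brendle's theorem~\cite{Brendle3}, a non-flat, non-collapsed steady GRS is the Bryant soliton. In dimension four, Bamler, Chow, Deng, Ma and Zhang~\cite{BCDMZ} showed that the tangent flow at infinity of a steady singularity model that is not Ricci-flat is $\R\times\Sp^3/\Gamma$, or $\R^2\times\Sp^2$, or a $\mathbb Z_2$-quotient of the latter. Non-trivial groups do occur. Appleton~\cite{Appleton} constructed a steady GRS with $\Gamma=\mathbb Z_m$ on the line bundle $\OO(-m)\to\mathbb{CP}^1$ for every $m\ge3$.

The known uniqueness theorems all need a further hypothesis, such as a sign of the curvature~\cite{Brendle4,Deng,DZ,Fang}, a group action~\cite{DW}, or a bound on the kernel of the stability operator~\cite{Law}. When $\Gamma$ is trivial, Chan and Lai have shown that the cylindrical end alone forces the Bryant soliton; see the account in~\cite[Section~1.1]{Fang}. Our starting point is the work of Ribeiro and Tran~\cite{RT}, who classified the simply connected, irreducible steady GRS that are conformally K\"ahler and have an isoparametric potential. In their class, each lens space $\Sp^3/\mathbb Z_m=\partial\OO(-m)$, $m\geq 3$, has exactly one non-collapsed cap.

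We ask what remains of this picture when $\Gamma$ is arbitrary and all such hypotheses are dropped. The difficulty is that the condition at infinity carries no rate. A priori, solitons with the same $\Gamma$ could begin to look cylindrical only at larger and larger scales, and could hide more and more topology inside.

Let $\Gamma\subset O(n)$ be a finite group acting freely on $\Sp^{n-1}$, and let $R$ denote the scalar curvature. We say that a steady GRS \emph{has link} $\Sp^{n-1}/\Gamma$ if $R>0$ and every divergent sequence in $M$ has a subsequence $x_j$ with
\begin{equation}\label{link}
 (M,R(x_j)g,x_j)\longrightarrow\R\times\Sp^{n-1}/\Gamma
\end{equation}
in the smooth Cheeger--Gromov sense. Here and below, cylinders have scalar curvature one. We always scale the metric so that $R+|\nabla f|^2=1$.

A regular level $\Sigma$ of $f$ is an \emph{$\eps$-neck of radius $r$} if the universal cover of the slab $\{|f-f(\Sigma)|<r/\eps\}$, with the metric $r^{-2}g$, is $\eps$-close in $C^{[1/\eps]}$ to $(-1/\eps,1/\eps)\times\Sp^{n-1}$, the axial coordinate being $(f-f(\Sigma))/r$.

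Our main result assumes nothing about the interior of the soliton.

\begin{theorem}\label{finiteness}
For every $N$ there are, up to diffeomorphism, only finitely many four-manifolds that carry a steady GRS with link $\Sp^3/\Gamma$ and $|\Gamma|\le N$.

Moreover, every sequence of such solitons, based at maximum points of the potentials, has a subsequence that converges in the pointed Gromov--Hausdorff sense to a steady GRS with finitely many singular points. The tangent cones at these points have the form $\R^4/G$, and the convergence is smooth elsewhere. For every $\eps>0$, all sufficiently low levels of the limit potential are $\eps$-necks.
\end{theorem}

The bound on $|\Gamma|$ is necessary, as Appleton's examples show. For singularity models it is supplied by Perelman's non-collapsing theorem~\cite{Perelman}.

\begin{corollary}\label{models}
For every $\kappa>0$, the smooth $\kappa$-non-collapsed four-dimensional steady singularity models whose tangent flow at infinity has the form $\R\times\Sp^3/\Gamma$ fall into finitely many diffeomorphism types.
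\end{corollary}

\begin{remark}
Theorem~\ref{finiteness} is the counterpart for steady solitons of the finiteness theorems of Anderson--Cheeger~\cite{AC} and Cheeger--Naber~\cite{CN} for bounded Ricci curvature. Those theorems take a diameter bound and a volume bound as hypotheses, whereas here both must be extracted from $\Gamma$. For shrinking solitons with an entropy bound, orbifold compactness and a local form of diffeomorphism finiteness are known~\cite{BY,HM}. The compactness theorems for steady solitons in~\cite{CMZ,Hsiao} assume conditions on the curvature or on the harmonic radius.
\end{remark}

\begin{remark}
Theorem~\ref{finiteness} falls short of a classification. We do not prove that Appleton's soliton is the only one with its link, and the number of diffeomorphism types is not estimated effectively. Solitons whose tangent flow is $\R^2\times\Sp^2$, or a quotient of it, are not covered.
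\end{remark}

Our approach is to follow the neck from infinity towards the tip. This is the forward time direction of the associated Ricci flow, so pseudolocality applies. It shows that a cap cannot form as long as the injectivity radius of the neck is large. Once the neck has reached a definite size, two maximum principles control everything that it encloses. This gives the following estimate in all dimensions.

\begin{theorem}\label{estimate}
Given $n\ge4$ and $\eps>0$, there is $C=C(n,\eps)$ with the following property. Let $(M^n,g,f)$ be a steady GRS with link $\Sp^{n-1}/\Gamma$, and put $m=|\Gamma|$. After a constant is added to $f$, the core $K=\{f\ge0\}$ is compact and non-empty, and:
\begin{enumerate}[label=(\alph*)]
\item Every level $\{f=-s\}$ with $s\ge0$ is an $\eps$-neck, on which
\[
 R\ge\frac1{C(m^2+s)},\qquad |\Rm|\le\frac C{m^2+s}.
\]
\item On $K$ we have $R\ge(Cm^2)^{-1}$ and $f\le Cm^2$. Moreover,
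\[
 \diam K\le Cm^2,\qquad \Vol K\le Cm^n.
\]
\item Every unit ball in $M$ has volume at least $e^{-Cm^2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) says that the necks persist down to radius $C|\Gamma|$. This order is optimal; see Proposition~\ref{sharp}. For an individual soliton, the existence of necks outside some compact set is proved in~\cite{BCDMZ}. For a fixed model cylinder, Bamler and Lai~\cite{BL} obtain uniform exponential asymptotics of the end by a different method. What is new in Theorem~\ref{estimate} is the sharp dependence on $\Gamma$ in (a) and the control of the core.
\end{remark}

Since the constants in Theorem~\ref{estimate} do not depend on $\Gamma$, we also obtain a quantitative restriction on the topology.

\begin{corollary}\label{HT}
There is a universal constant $C$ such that every four-dimensional steady GRS with link $\Sp^3/\Gamma$ is orientable, and its Euler characteristic and signature satisfy
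\[
 2\chi(M)-3|\tau(M)|\ge-C|\Gamma|^2 .
\]
In particular, $b_2(M)\le C|\Gamma|^2$ if the intersection form of $M$ is definite.
\end{corollary}

Section~\ref{preliminary} contains the soliton identities, the quoted results on the Ricci flow, and a qualitative description of the end. The necks are propagated in Section~\ref{necks}. In Section~\ref{core} we estimate the core, prove Theorem~\ref{estimate} and Corollary~\ref{HT}, and test the estimate on Appleton's solitons. Theorem~\ref{finiteness} and Corollary~\ref{models} are proved in Section~\ref{final}.

\section{Preliminaries}\label{preliminary}

From now on $(M^n,g,f)$, $n\ge4$, is a steady GRS with link $\Sp^{n-1}/\Gamma$, and $m=|\Gamma|$. Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $n$. We write $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. Hamilton's identities~\cite{Hamilton} read
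\begin{equation}\label{identities}
 R+|\nabla f|^2=1,\qquad \Delta f=-R,\qquad \Delta_ff=-1,\qquad \Delta_fR=-2|\Ric|^2 .
\end{equation}
In particular, $|\nabla f|\le1$ and $f$ has no local minimum. The equation $\Delta_f\Rm=\Rm*\Rm$ and Kato's inequality give a constant $c_0=c_0(n)$ such that
\begin{equation}\label{rmeq}
 \Delta_f|\Rm|\ge-c_0|\Rm|^2\quad\text{where }\Rm\ne0 .
\end{equation}
From \eqref{identities} we also get
\begin{equation}\label{expo}
 \Delta_fe^{f/2}\le-\tfrac14e^{f/2}.
\end{equation}
If $\varphi_t$ is the flow of $\nabla f$, then $g(t)=\varphi_t^*g$, $t\in\R$, is a Ricci flow.

We use four results from the literature.

\begin{enumerate}[label=(R\arabic*)]
\item\label{oneend} (Munteanu--Wang \cite[Theorem~4.2]{MW}) A steady GRS that is not Ricci-flat has exactly one end.

\item\label{pseudo} (Perelman's pseudolocality~\cite{Perelman}, in the form due to Lu~\cite{Lu}) For every $v>0$ there is $\eps_1=\eps_1(n,v)>0$ with the following property. Let $g(t)$, $0\le t\le(\eps_1L)^2$, be a complete Ricci flow with bounded curvature. Suppose that at time zero $|\Rm|\le L^{-2}$ on $B(x_0,L)$ and $\Vol B(x_0,L)\ge vL^n$. Then $|\Rm|(x_0,t)\le(\eps_1L)^{-2}$ for all these $t$.

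\item\label{pinched} (Brendle--Huisken--Sinestrari \cite{BHS}) An ancient Ricci flow on a closed manifold of dimension $k\ge3$ has constant sectional curvature, provided that $|\Rm-R\,\mathcal I|\le\eps(k)R$ at all points and times. Here $\mathcal I$ is the tensor of constant sectional curvature with scalar curvature one, and $\eps(k)>0$ is small. This is a special case of the pinching theorems of~\cite{BHS}.

\item\label{comparison} (Wei--Wylie \cite{WW}) Suppose that $\Ric+\nabla^2f\ge0$ and $|\nabla f|\le1$. Then the distance $d$ from any point $x$ satisfies $\Delta_fd\le(n-1)/d+1$ in the barrier sense, and
\[
 \int_{B(x,D)}e^{-f}\le e^DD^n\int_{B(x,1)}e^{-f}\qquad(D\ge1).
\]
\end{enumerate}

We measure the deviation from a shrinking cylinder as follows. At a regular point of $f$, put $\nu=\nabla f/|\nabla f|$ and $h=g-\nu\otimes\nu$, and set
\begin{equation}\label{defect}
 \mathcal C_{ijk\ell}=\frac{h_{ik}h_{j\ell}-h_{i\ell}h_{jk}}{(n-1)(n-2)},\qquad
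 \delta=\Bigl|\frac{\Rm}R-\mathcal C\Bigr|
 +\Bigl|\frac{\langle\nabla R,\nabla f\rangle}{R^2}-\frac2{n-1}\Bigr| .
\end{equation}
We write $\Sigma_s=\{f=-s\}$. The next lemma is qualitative; compare~\cite{BCDMZ}.

\begin{lemma}\label{end}
At infinity, $|\Rm|\to0$, $\delta\to0$ and $f\to-\infty$. For large $s$, the level $\Sigma_s$ is diffeomorphic to $\Sp^{n-1}/\Gamma$, and $\max_{\Sigma_s}R/\min_{\Sigma_s}R\to1$ as $s\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{identities} and \eqref{link}, at infinity we have
\[
 \frac{\langle\nabla R,\nabla f\rangle}{R^2}=\frac{\Delta R+2|\Ric|^2}{R^2}\longrightarrow\frac2{n-1},
 \qquad \frac{|\nabla R|}{R^{3/2}}\longrightarrow0 .
\]
Since $|\nabla f|\le1$, this forces $R\to0$. Hence $|\Rm|\to0$ and $|\nabla f|\to1$.

Let $x_j$ be as in \eqref{link}. In the rescaled metrics, the functions $R(x_j)^{1/2}(f-f(x_j))$ have gradient of length tending to one, and their Hessians $-R(x_j)^{1/2}\Ric$ tend smoothly to zero. They therefore subconverge to an axial coordinate of the cylinder. It follows that $\delta\to0$. It also follows that the component of the level through a distant point is a cross-section of an almost cylindrical region, on which $R$ is almost constant.

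Choose a compact set $K_0$ outside which $|\nabla f|\ge\frac12$ and $\langle\nabla R,\nabla f\rangle>0$, and a distant cross-section $S$ with $\max_SR<\min_{K_0}R$. Along the flow of $-\nabla f/|\nabla f|^2$ starting on $S$, the function $R$ decreases, so the flow never meets $K_0$. It thus defines a proper embedding of $S\times[0,\infty)$, along which $f$ decreases at unit rate. By \ref{oneend}, the complement of the image is bounded. This proves the remaining assertions.
\end{proof}

In particular, $f$ is proper and attains its maximum, and $g(t)$ has bounded curvature. The rates in Lemma~\ref{end} may depend on the soliton. Our task is to remove this dependence.

\section{Propagation of necks}\label{necks}

In this section we run a continuity argument on the levels of $f$. We first show that a curvature bound extends a definite distance beyond an almost round level, and then use this bound to improve the roundness.

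\subsection{Good levels}
Fix a small $\eps_0=\eps_0(n)>0$. We call $s$ \emph{good} if, for every $\sigma\ge s$, the level $\Sigma_\sigma$ is non-empty and
\begin{equation}\label{good}
 R\le\eps_0\ \text{ and }\ \delta\le\eps_0\ \text{ on }\Sigma_\sigma,\qquad
 \max_{\Sigma_\sigma}R\le2\min_{\Sigma_\sigma}R .
\end{equation}
The first condition makes the level regular, so that $\delta$ is defined. By Lemma~\ref{end}, all large $s$ are good, and every good level is diffeomorphic to $\Sp^{n-1}/\Gamma$. For good $s$ we put
\[
 r(s)=\bigl(\max\nolimits_{\Sigma_s}R\bigr)^{-1/2}.
\]
Along an integral curve of $-\nabla f/|\nabla f|^2$ through good levels, \eqref{defect} gives
\begin{equation}\label{growth}
 \frac1{n-1}\le\frac d{ds}\Bigl(\frac1R\Bigr)=\frac{\langle\nabla R,\nabla f\rangle}{R^2|\nabla f|^2}\le\frac3{n-1}.
\end{equation}
Thus $r$ is continuous and increases to infinity. Moreover, for some $A=A(n)$,
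\begin{equation}\label{behind}
 |\Rm|\le A\,r(s)^{-2}\quad\text{on }\{f\le-s\}.
\end{equation}

The group $\Gamma$ enters the estimates only through the following lemma.

\begin{lemma}\label{level}
Let $s$ be good, and write $\Sigma=\Sigma_s$ and $r=r(s)$. The universal cover $\widetilde\Sigma$ satisfies $\diam\widetilde\Sigma\le Cr$ and $\inj\widetilde\Sigma\ge cr$. The sectional curvatures of $\Sigma$ lie in $[cr^{-2},Cr^{-2}]$, and
\[
 \inj\Sigma\ge\frac{cr}m,\qquad \Area\Sigma\le\frac{Cr^{n-1}}m .
\]
\end{lemma}

\begin{proof}
The second fundamental form of $\Sigma$ is the restriction of $-\Ric/|\nabla f|$, so it is $O(R)$. By the Gauss equation and \eqref{good}, the sectional curvatures of $\Sigma$, multiplied by $(n-1)(n-2)r^2$, lie in $[\frac25,\frac65]$ when $\eps_0$ is small. The theorems of Myers and Bishop bound the diameter and volume of $\widetilde\Sigma$. Klingenberg's estimate for simply connected, strictly quarter-pinched manifolds gives $\inj\widetilde\Sigma\ge cr$.

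The deck group has order $m$, which gives the area bound. Suppose that a non-trivial deck transformation moves a point $p$ a distance $\ell$. The orbit of $p$ under the cyclic group that it generates lies in $\overline B(p,m\ell)$. If $m\ell$ were less than a small multiple of $r$, this orbit would have a unique center of mass, which would be a fixed point. Hence $\ell\ge cr/m$, and the bound on $\inj\Sigma$ follows.
\end{proof}

\subsection{A curvature bound beyond a good level}
The next proposition is the central step.

\begin{proposition}\label{ahead}
There are $\theta>0$ and $\Lambda_0$, depending only on $n$, with the following property. Let $s$ be good with $r=r(s)\ge\Lambda_0m$, and put $y=f+s$. Then
\[
 |\Rm|\le3Ar^{-2}\quad\text{on }\{y\le\theta r^2\}.
\]
Moreover, the flow of $\nabla f/|\nabla f|^2$ identifies this set with $\Sigma_s\times(-\infty,\theta r^2]$, and for $|y|\le\theta r^2$ we have
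\begin{equation}\label{product}
 \tfrac12\bigl(dy^2+g|_{\Sigma_s}\bigr)\le g\le2\bigl(dy^2+g|_{\Sigma_s}\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The idea is to look at the first level on which the curvature reaches a small constant $\alpha$. A barrier shows that the curvature decays exponentially below that level, and pseudolocality forbids such a sudden onset.

The constants $\alpha$, $\theta$, $L$ and $\Lambda_0$ are chosen in this order, and depend only on $n$. We require that $16c_0\alpha<1$, that $16c_0A\theta\le1$, and that $|\Rm|\le\alpha$ imply $R\le\frac12$. Put $b=Ar^{-2}$. Since $r\ge\Lambda_0$, we may assume $b<\alpha$. Define
\[
 T_1=\sup\{T\ge0:\ |\Rm|\le\alpha\text{ on }\{y\le T\}\}.
\]
This set contains $0$ by \eqref{behind}. It is bounded, because $R=1$ at a maximum point of $f$. Since $f$ has no local minimum, $|\Rm|\le\alpha$ on all of $\{y\le T_1\}$. Since $f$ is proper, there is a point $x_1$ with
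\begin{equation}\label{first}
 y(x_1)=T_1,\qquad |\Rm|(x_1)=\alpha .
\end{equation}
Set $T=\min\{T_1,2\theta r^2\}$. On $\{y\le T\}$ we have $|\nabla f|^2\ge\frac12$, so this set is identified with $\Sigma_s\times(-\infty,T]$.

\medskip
\noindent\textbf{Step 1: the barrier.} We claim that
\begin{equation}\label{barrier}
 |\Rm|\le2b+\alpha e^{(y-T)/2}\quad\text{on }\{y\le T\}.
\end{equation}
For $y\le0$ this follows from \eqref{behind}. On the compact slab $\{0\le y\le T\}$, let $u=|\Rm|$ and $B=B_1+B_2$, where
\[
 B_1=b\Bigl(1+\frac y{2\theta r^2}\Bigr)\le2b,\qquad B_2=\alpha e^{(y-T)/2}\le\alpha .
\]
By \eqref{identities} and \eqref{expo},
\[
 \Delta_fB_1=-\frac{b^2}{2A\theta}\le-2c_0B_1^2,\qquad
 \Delta_fB_2\le-\tfrac14B_2\le-2c_0B_2^2 .
\]
Hence $\Delta_fB\le-c_0B^2$. Also $u\le B$ on the boundary of the slab.

Suppose that $\mu=\max\,(u-B)e^{-y/2}$ is positive. Then $u-B-\mu e^{y/2}$ attains the maximum value zero at an interior point, where $u>0$. At that point, \eqref{rmeq} and \eqref{expo} yield
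\[
 0\ge\Delta_f\bigl(u-B-\mu e^{y/2}\bigr)
 \ge-c_0(u^2-B^2)+\tfrac14\mu e^{y/2}
 =\mu e^{y/2}\bigl(\tfrac14-c_0(u+B)\bigr).
\]
But $c_0(u+B)\le4c_0\alpha<\frac14$. This contradiction proves \eqref{barrier}.

\medskip
\noindent\textbf{Step 2: comparison with a product.} On $\{y\le T\}$ we have
\[
 g=|\nabla f|^{-2}dy^2+g_y,\qquad \partial_yg_y=-2|\nabla f|^{-2}\Ric .
\]
By \eqref{barrier}, the integral of $|\Rm|$ along a flow line, from $0$ to any $y\in[-2\theta r^2,T]$, is at most $4A\theta+2\alpha$ in absolute value. If $\alpha$ and $\theta$ are small, then \eqref{product} holds for $-2\theta r^2\le y\le T$.

\medskip
\noindent\textbf{Step 3: pseudolocality.} Suppose that $T=T_1$. Let $x_0=\varphi_{-4L}(x_1)$. Since $\frac12\le|\nabla f|^2\le1$ along the flow line, $T-4L\le y(x_0)\le T-2L$. Therefore
\[
 B(x_0,L)\subset\{T-5L\le y\le T-L\}.
\]
Once $L$ is fixed, we take $\Lambda_0$ so large that $5L\le2\theta r^2$, that $2b\le\frac12L^{-2}$, and that $\Sigma_s$ has sectional curvature at most $L^{-2}$ and injectivity radius at least $L$. The last requirement is met by Lemma~\ref{level}, since $r/m\ge\Lambda_0$.

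By Step 2, $B(x_0,L)$ contains the ball of radius $L/2$ of the product metric. G\"unther's volume comparison then gives
\[
 \Vol B(x_0,L)\ge vL^n,
\]
where $v=v(n)$ does not depend on $L$. Let $\eps_1=\eps_1(n,v)$ be as in \ref{pseudo}, and fix $L\ge1$ such that
\[
 \alpha e^{-L/2}\le\tfrac12L^{-2},\qquad 4L\le(\eps_1L)^2,\qquad (\eps_1L)^{-2}<\alpha .
\]
By \eqref{barrier}, $|\Rm|\le L^{-2}$ on $B(x_0,L)$. Applying \ref{pseudo} to $g(t)=\varphi_t^*g$, we obtain
\[
 |\Rm_g|(x_1)=|\Rm_{g(4L)}|(x_0)<\alpha,
\]
which contradicts \eqref{first}.

Consequently, $T=2\theta r^2$. For $y\le\theta r^2$, \eqref{barrier} gives $|\Rm|\le2b+\alpha e^{-\theta r^2/2}\le3b$, provided that $\Lambda_0$ is large. The remaining assertions were proved above.
\end{proof}

\subsection{Improvement of roundness}
The levels may be highly collapsed at the scale $r$, so we work on their universal covers.

\begin{lemma}\label{round}
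For every $\eps>0$ there is $\Lambda=\Lambda(n,\eps)\ge\Lambda_0$ with the following property. If $s$ is good and $r(s)\ge\Lambda m$, then $\Sigma_s$ is an $\eps$-neck of radius $r(s)$, and the three inequalities in \eqref{good} are strict on $\Sigma_s$.
\end{lemma}

\begin{proof}
Take any sequence of solitons $(M_j,g_j,f_j)$, with groups of order $m_j$, and good levels $\Sigma_j$ of radius $r_j$ such that $r_j/m_j\to\infty$. It suffices to prove the conclusions along a subsequence. Let $y_j=f_j-f_j(\Sigma_j)$, and let $x_j\in\Sigma_j$ be a point with $R(x_j)=r_j^{-2}$.

Put $W_j=\{y_j<\theta r_j^2/2\}$. For $t\le\theta r_j^2/2$, the map $\varphi_t$ sends $W_j$ into $\{y_j\le\theta r_j^2\}$. By Proposition~\ref{ahead}, the Ricci flows
\[
 \hat g_j(t)=r_j^{-2}g_j(r_j^2t),\qquad t\le\theta/2,
\]
satisfy $|\Rm|\le3A$ on $W_j$. Lift them to the universal covers $\widetilde W_j$, which are products of $\widetilde\Sigma_j$ with a half-line, and choose lifts $\tilde x_j$ of $x_j$.

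At time zero, the ball of radius $\theta r_j/4$ about $\tilde x_j$ is relatively compact. By \eqref{product} and Lemma~\ref{level}, the unit ball about $\tilde x_j$ has volume at least $c$. Hamilton's compactness theorem, in the local form of~\cite[Appendix~E]{KL}, gives a subsequence converging smoothly to a complete ancient Ricci flow $g_\infty(t)$, $t<\theta/2$.

We next show that the limit splits. The $\hat g_j(0)$-gradient of $y_j/r_j$ is the vector field $r_j\nabla f_j$, which is invariant under $\varphi_t$. Hence, with respect to each metric $\hat g_j(t)$, its length tends to one and its covariant derivative has norm at most $r_j\cdot Cr_j^{-2}$. Thus $y_j/r_j$ subconverges smoothly to a function $z$ whose $g_\infty(0)$-gradient is a unit parallel field for every $g_\infty(t)$. This field lies in the kernel of the Ricci tensor, so its dual one-form is $dz$ at all times. Therefore
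\[
 g_\infty(t)=dz^2+k(t)
\]
for a Ricci flow $k(t)$ on $Y=\{z=0\}$. The rescaled levels $\widetilde\Sigma_j$ have bounded diameter and converge smoothly to $Y$. So $Y$ is closed and simply connected.

For $t\le0$, the image $\varphi_t(\Sigma_j)$ lies in the union of the good levels. Passing \eqref{good} to the limit gives $|\Rm-R\,\mathcal I|\le\eps_0R$ for $k(t)$, $t\le0$. If $\eps_0$ is small, \ref{pinched} shows that $k(0)$ has constant sectional curvature. Its scalar curvature at the base point is one. Hence $g_\infty(0)$ is the round cylinder $\R\times\Sp^{n-1}$.

It follows that $\Sigma_j$ is an $\eps$-neck of radius $r_j$ for large $j$, and that $r_j^2R\to1$ uniformly on $\Sigma_j$. Since $\langle\nabla R,\nabla f\rangle=\Delta R+2|\Ric|^2$, we also have $\delta\to0$ uniformly on $\Sigma_j$. As $r_j\to\infty$, the inequalities in \eqref{good} are eventually strict.
\end{proof}

\begin{proposition}\label{reach}
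Let $\Lambda=\Lambda(n,\eps)$ be as in Lemma~\ref{round}. There is a good $s_0$ with $r(s_0)=\Lambda m$. For every $s\ge s_0$, the level $\Sigma_s$ is an $\eps$-neck of radius $r(s)$.
\end{proposition}

\begin{proof}
Let $s_*\ge-\max f$ be the infimum of the good values. Since $f$ has no local minimum, every point of $\Sigma_{s_*}$ is a limit of points on good levels. Hence $R\le\eps_0$ on $\Sigma_{s_*}$, the level is regular, and the other conditions in \eqref{good} pass to the limit. So $s_*$ is good.

Suppose that $r(s_*)\ge\Lambda m$. By Lemma~\ref{round}, the inequalities \eqref{good} are strict on $\Sigma_{s_*}$. Since $f$ is proper, they then hold on all nearby levels, contrary to the choice of $s_*$. Thus $r(s_*)<\Lambda m$. As $r$ increases continuously to infinity, it takes the value $\Lambda m$. The last assertion follows from Lemma~\ref{round}.
\end{proof}

\section{Geometry and topology of the core}\label{core}

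Fix $\eps>0$, and add a constant to $f$ so that $s_0=0$ in Proposition~\ref{reach}. We write
\[
 K=\{f\ge0\},\qquad \Sigma=\partial K,\qquad r=\Lambda m .
\]
In this section $C$ may also depend on $\eps$.

\subsection{Interior estimates}
Comparing the scalar curvature with a function of the potential is a familiar device; see~\cite{CLY}. The version we need is the following.

\begin{lemma}\label{interior}
For every $x\in K$,
\begin{equation}\label{twobounds}
 \frac1{R(x)}+\frac2nf(x)\le2r^2,\qquad d(x,\Sigma)\le2f(x)+n .
\end{equation}
Moreover, $\int_KR\le\Area\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{identities},
\[
 \Delta_f\Bigl(\frac1R+\frac2nf\Bigr)=\frac{2|\Ric|^2}{R^2}+\frac{2|\nabla R|^2}{R^3}-\frac2n\ge0 .
\]
On $\Sigma$ we have $f=0$ and $1/R\le2r^2$. The maximum principle on the compact set $K$ gives the first inequality.

For the second, let $d$ be the distance from $x$ and put $\rho=\sqrt{d^2+n^2}$. By \ref{comparison},
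\[
 \Delta_f\rho\le\frac1\rho+\frac d\rho\Bigl(\frac{n-1}d+1\Bigr)=\frac{n+d}\rho\le\sqrt2
\]
in the barrier sense. Thus $\Delta_f(f+\rho/2)<0$, and the minimum of $f+\rho/2$ over $K$ is attained at a point $p\in\Sigma$. Hence $d(x,p)\le\rho(p)\le2f(x)+n$.

Finally, $\int_KR=-\int_K\Delta f=\int_\Sigma|\nabla f|\le\Area\Sigma$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{estimate}}]
On $\Sigma$ we have $r^2\le1/R\le2r^2$. Part (a) therefore follows from Proposition~\ref{reach}, \eqref{growth} and \eqref{behind}.

By \eqref{twobounds}, on $K$ we have $R\ge1/(2r^2)$, $f\le nr^2$ and $d(\cdot,\Sigma)\le2nr^2+n$. Since $\diam\Sigma\le Cr$, we get $\diam K\le Cm^2$. Lemmas~\ref{level} and~\ref{interior} also give
\[
 \Vol K\le2r^2\int_KR\le\frac{Cr^{n+1}}m\le Cm^n .
\]
This proves (b).

If $f(x)\le0$, then $x$ lies on a good level of radius at least $\Lambda_0m$. This level has injectivity radius at least one and sectional curvature at most one, so \eqref{product} gives $\Vol B(x,1)\ge c$. If $x\in K$, choose a nearest point $p\in\Sigma$ and put $D=d(x,p)+1\le Cm^2$. We have $f\ge-1$ on $B(x,1)$ and $f\le1$ on $B(p,1)$. Hence \ref{comparison} yields
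\[
 e\Vol B(x,1)\ge\int_{B(x,1)}e^{-f}\ge e^{-D}D^{-n}\int_{B(p,1)}e^{-f}\ge c\,e^{-D}D^{-n},
\]
which proves (c).
\end{proof}

\subsection{Sharpness of the neck radius}
We now check that the radius $\Lambda m$ in Proposition~\ref{reach} has the correct order.

\begin{proposition}\label{sharp}
Let $\eps$ be small and $m\ge31$. On Appleton's non-collapsed soliton on $\OO(-m)$, every level of $f$ that is an $\eps$-neck has radius greater than $m/124$.
\end{proposition}

\begin{proof}
We use the description in~\cite[Sections~4 and~5]{RT}. The metric is $dt^2+p(t)^2\vartheta^2+q(t)^2h$, where $\vartheta^2+h$ is locally the unit round metric on $\Sp^3$ and $\vartheta$ is the Hopf connection form. We may take $f(0)=0$. Then $p(0)=q'(0)=0$, $p'(0)=m$ and $q(0)=q_0>0$. For $t>0$ one has $p',q'>0$, $-1\le f'<0$ and $p<q$. With $w=qq'$, the soliton equations give
\[
 (q^2e^{-f}p')'\ge0,\qquad w'+\Bigl(\frac{p'}p-f'\Bigr)w=4-\frac{2p^2}{q^2}.
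\]
The second relation implies $w'\le4$, so $q^2\le q_0^2+4t^2$. The first then implies $p'\ge me^{-t}q_0^2/(q_0^2+4t^2)$. At $t_0=\min\{1,q_0\}$ we obtain
\[
 \frac{mt_0}{5e}\le p(t_0)<q(t_0)\le\sqrt5\,q_0 ,
\]
and hence $mt_0<31q_0$. For $m\ge31$ this forces $t_0=1$, so $q\ge q_0>m/31$.

The intrinsic scalar curvature of a level is $8/q^2-2p^2/q^4\le8/q^2$. On an $\eps$-neck of radius $r$ it is at least $1/(2r^2)$. Therefore $r\ge q/4>m/124$.
\end{proof}

\subsection{The Hitchin--Thorpe inequality}

\begin{proof}[{\bf Proof of Corollary~\ref{HT}}]
Take $n=4$ and fix $\eps$, so that all constants are universal. The end $E=\{f\le0\}$ is a product $\Sigma\times[0,\infty)$, so $M$ is diffeomorphic to the interior of $K$.

We first show that $\pi_1(E)\to\pi_1(M)$ is onto. Let $M'\to M$ be the cover corresponding to its image. Then $E$ lifts homeomorphically to a region $E'\subset M'$ with compact boundary. If the cover were non-trivial, the preimage of $E$ would have a second unbounded component. Then $M'$ would have at least two ends, contrary to \ref{oneend}. Since $\Sp^3/\Gamma$ is orientable, so is $M$. Moreover, $\pi_1(M)$ is finite and $\partial K$ is connected. Hence $b_1=b_3=0$ and $\chi(M)=1+b_2(M)$.

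By Lemma~\ref{level}, $\Area\Sigma\le Cm^2$. From \eqref{identities},
\[
 \operatorname{div}(R\nabla f-\nabla R)=2|\Ric|^2-R^2 .
\]
On $\Sigma$, both $R$ and $\langle\nabla R,\nu\rangle$ are bounded by \eqref{good}. Since $R\le1$, Lemma~\ref{interior} gives
\begin{equation}\label{ricci}
 2\int_K|\Ric|^2\le\int_KR+C\Area\Sigma\le Cm^2 .
\end{equation}

The Chern--Gauss--Bonnet formula and the signature formula of~\cite{APS} combine to give
\[
 4\pi^2\bigl(2\chi(K)\pm3\tau(K)\bigr)
 =\int_K\Bigl(2|W^\pm|^2+\frac{R^2}{24}-\frac12\Bigl|\Ric-\frac R4g\Bigr|^2\Bigr)
 +\int_\Sigma P_\pm\mp12\pi^2\eta(\Sigma).
\]
Here $\eta(\Sigma)$ is the eta invariant, and $P_\pm$ are universal polynomials in the curvature of $M$ and the second fundamental form of $\Sigma$. Thus $|P_\pm|\le C$. The level $\Sigma$ has sectional curvature in $[0,1]$ and injectivity radius at least one. For such a manifold, Cheeger and Gromov~\cite{CG} proved that $|\eta(\Sigma)|\le C\Area\Sigma$. Together with \eqref{ricci}, this yields $2\chi\pm3\tau\ge-Cm^2$.

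If the intersection form is definite, then $|\tau|=b_2$, and the inequality becomes $2-b_2\ge-Cm^2$.
\end{proof}

\section{Compactness and finiteness}\label{final}

In this section $n=4$. A conformal change turns Theorem~\ref{estimate} into a two-sided Ricci bound, and we conclude with the regularity theory for that setting.

\subsection{Domains with bounded Ricci curvature}
Call a sequence $(X_j,p_j)$ of complete pointed Riemannian four-manifolds \emph{admissible} if $|\Ric|\le H$ and $\Vol B(p_j,1)\ge1/H$ for some constant $H$. The following statement collects results of Anderson~\cite{Anderson}, Colding~\cite{Colding}, Cheeger--Colding~\cite{CC} and Cheeger--Naber~\cite{CN}.

\begin{theorem}\label{regularity}
An admissible sequence has a subsequence that converges in the pointed Gromov--Hausdorff sense to a space $X$, and the volumes of balls converge. Away from a locally finite singular set, $X$ is a $C^{1,\beta}$ Riemannian manifold and the convergence is $C^{1,\beta}$, for $0<\beta<1$. Every tangent cone of $X$ has the form $\R^4/G$, where $G$ acts freely on $\Sp^3$ and is trivial exactly at the regular points. If moreover $\Ric\to0$ and $\rho^{-4}\Vol B(x,\rho)$ is independent of $\rho$ for some $x\in X$, then $X$ is such a cone with vertex $x$.
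\end{theorem}

The number $|G|$ is the reciprocal of the volume density at the point, and we call it the \emph{order} of the point. The finiteness theorem of~\cite{CN} is stated for closed manifolds, while we need it for domains. We include the proof of this variant, which follows the bubble analysis of~\cite{AC,CN}.

\begin{lemma}\label{domains}
Let $X_j\to X$ be a convergent admissible sequence. Let $\Omega\subset X$ be a compact domain bounded by a closed hypersurface in the regular part. Let $\Omega_j\subset X_j$ be compact domains converging to $\Omega$, whose boundaries converge in $C^1$. Then a subsequence of the $\Omega_j$ consists of mutually diffeomorphic manifolds.
\end{lemma}

\begin{proof}
We argue by induction on the largest order of a point of $\Omega$, for all admissible sequences at once. If it is one, then $\Omega_j$ is diffeomorphic to $\Omega$ for large $j$.

Let $x\in\Omega$ have order $k\ge2$. We shall find an arbitrarily small domain $U\ni x$, bounded by a spherical space form, such that the corresponding domains $U_j$ are mutually diffeomorphic along a subsequence. This suffices. Indeed, once it is done at each of the finitely many singular points, $\Omega_j$ is obtained by gluing a fixed finite collection of compact manifolds along spherical space forms. The mapping class group of a three-dimensional spherical space form is finite~\cite{McCullough}, so only finitely many manifolds arise.

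\medskip
\noindent\textbf{Step 1: the bubble.} Let $V_j(y,\rho)$ be the volume of $B(y,\rho)\subset X_j$ divided by that of a $\rho$-ball in the hyperbolic space of curvature $-H$. It is non-increasing in $\rho$ and tends to one as $\rho\to0$. Define $V$ on $X$ in the same way. Then $V(x,\rho)\le1/k$, and $V(x,\rho)\to1/k$ as $\rho\to0$.

Fix $a$ with $1/k<a<1/(k-1)$. Choose $x_j\to x$, and $\rho_0>0$ such that $x$ is the only singular point of $\overline B(x,\rho_0)$. Let $\rho_j$ be the largest $\rho\le\rho_0$ for which
\[
 V_j(y,\rho)\ge a\quad\text{for all }y\in\overline B(x_j,\rho_0).
\]
Volume convergence at $x$ gives $\rho_j\to0$. Hence $V_j(y_j,\rho_j)=a$ at some point $y_j$ of this ball. If the $y_j$ accumulated at a regular point, then $V_j(y_j,\rho_j)$ would accumulate at one. So $y_j\to x$.

Rescale distances by $1/\rho_j$. The resulting sequence, based at $y_j$, is admissible and has $\Ric\to0$. Let $(Z,z)$ be a subsequential limit. Every unit ball of $Z$ has Euclidean volume ratio at least $a$, so every point of $Z$ has order less than $k$.

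\medskip
\noindent\textbf{Step 2: the neck.} By monotonicity, the asymptotic volume ratio of $Z$ lies in $[1/k,a]$. A blow-down of $Z$ is again the limit of an admissible sequence with $\Ric\to0$, and its volume ratio is constant. By Theorem~\ref{regularity}, this ratio is the reciprocal of an integer, and so it equals $1/k$.

Monotonicity now shows that $V_j(y_j,\sigma_j)\to1/k$ whenever $\sigma_j\to0$ and $\sigma_j/\rho_j\to\infty$. By Theorem~\ref{regularity}, every limit at such scales is a cone $\R^4/G$ with vertex at the limit of $y_j$. Consequently, if $L$ is large, the following holds for all large $j$: for each $\sigma\in[L\rho_j,1/L]$, the annulus $\{\sigma/10<d(y_j,\cdot)<10\sigma\}$, rescaled by $1/\sigma$, is as close as we wish in $C^{1,\beta}$ to an annulus in a flat cone.

Patch the radial vector fields of these charts with a partition of unity. We obtain a vector field along which $d(y_j,\cdot)$ increases at almost unit speed. Each of its integral curves crosses the central cross-section of each chart exactly once, and transversally. Hence the region between the cross-sections at the scales $L\rho_j$ and $1/L$ is a product.

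Let $\Omega_j'\subset U_j$ be the compact domains bounded by these two cross-sections. They differ by a collar, so they are diffeomorphic. The charts have uniform $C^{2,\beta}$ bounds. Thus, along a subsequence, $U_j$ converges to a domain $U\subset X$, the rescaled $\Omega_j'$ converge to a domain $\Omega'\subset Z$, and the boundaries converge in $C^1$ inside the regular parts. By Step 1, the induction hypothesis applies to $\Omega'$. Therefore the $\Omega_j'$, and with them the $U_j$, are mutually diffeomorphic along a subsequence.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[{\bf Proof of Theorem~\ref{finiteness}}]
Let $(M_j,g_j,f_j)$ be a sequence of four-dimensional steady GRS with links $\Sp^3/\Gamma_j$ and $|\Gamma_j|\le N$. Fix $\eps$, and normalize $f_j$ and define $K_j$ as in Section~\ref{core}. Let $p_j\in K_j$ be a maximum point of $f_j$. In this proof, constants may depend on $N$ but not on $j$.

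By Theorem~\ref{estimate}, we have $f_j\le C$ and $\diam K_j\le C$, and all unit balls have volume at least $1/C$. By Proposition~\ref{ahead}, the curvature is uniformly bounded on $\{f_j\le2\}$. This set is preserved by $\varphi_t$ for $t\le0$, so Shi's estimates bound all derivatives of the curvature on $\{f_j\le1\}$.

To handle the core we use a conformal change, which was introduced for shrinking solitons by Z.~Zhang~\cite{Zhang}. Fix a smooth non-decreasing function $\psi$ that is constant on $(-\infty,-2]$ and satisfies $\psi(t)=t$ for $t\ge-1$. Set
\[
 \bar g_j=e^{-\psi(f_j)}g_j .
\]
These metrics are uniformly equivalent to the $g_j$. On $\{f_j>-1\}$, dropping the index, the conformal change formulas together with \eqref{grs} and \eqref{identities} give
\begin{equation}\label{conformal}
 \begin{aligned}
 \Ric_{\bar g}&=\Ric_g+\nabla^2f+\tfrac12df\otimes df+\tfrac12(\Delta_ff)\,g
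 =\tfrac12\bigl(df\otimes df-e^f\bar g\bigr),\\
 \Delta_{\bar g}f&=e^f\Delta_ff=-e^f .
 \end{aligned}
\end{equation}
So $\Ric_{\bar g_j}$ is uniformly bounded there. It is also uniformly bounded on $\{f_j\le0\}$, where $\Rm_{g_j}$, $\nabla f_j$ and $\nabla^2f_j$ are. Hence $(M_j,\bar g_j,p_j)$ is admissible.

Pass to a subsequence converging to a space $X$ as in Theorem~\ref{regularity}. The $f_j$ are uniformly Lipschitz and $0\le f_j(p_j)\le C$, so we may assume that they converge to a function $f_\infty$. The set $\Omega=\{f_\infty\ge0\}$ is compact, by the diameter bound and \eqref{product}. The singular set of $X$ lies in $\{f_\infty\ge1\}$, so it is finite.

In harmonic coordinates, \eqref{conformal} is an elliptic system for $(\bar g_j,f_j)$. Schauder estimates therefore improve the $C^{1,\beta}$ convergence to smooth convergence on the regular part of $\{f_\infty>-1\}$. On $\{f_\infty<1\}$ the convergence is smooth by the derivative bounds above. Thus $g_j$ converges to $g_\infty=e^{\psi(f_\infty)}\bar g_\infty$, and $(g_\infty,f_\infty)$ solves \eqref{grs} on the regular part. The conformal factor is positive and Lipschitz, so it does not affect the tangent cones.

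By \eqref{growth}, the radius of $\{f_j=-s\}$ is comparable to $\sqrt s$ for large $s$, uniformly in $j$. Lemma~\ref{round} then shows that, for each $\eps'>0$, this level is an $\eps'$-neck once $s$ exceeds a number independent of $j$. This property passes to the limit, which proves the second part of the theorem.

Finally, zero is a regular value of $f_\infty$, so $K_j\to\Omega$ with smooth convergence of the boundaries. By Lemma~\ref{domains}, a subsequence of the $K_j$ consists of mutually diffeomorphic manifolds. Since $M_j$ is diffeomorphic to the interior of $K_j$, no sequence of such solitons can have pairwise non-diffeomorphic underlying manifolds. This proves the first part.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{models}}]
It is shown in~\cite[Section~3]{BCDMZ} that a four-dimensional steady singularity model with tangent flow $\R\times\Sp^3/\Gamma$ at infinity satisfies \eqref{link}. The property of being $\kappa$-non-collapsed at all scales is scale invariant and passes to the limit cylinder. Balls of a fixed radius in that cylinder have volume at most $C/|\Gamma|$, so $|\Gamma|\le C/\kappa$. Theorem~\ref{finiteness} now applies.
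\end{proof}

\end{document}
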